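\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rh}{R_{\mathrm{hom}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Quantitative stochastic homogenization of gradient flows\\ with wiggly energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

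\begin{document}
\maketitle

\begin{abstract}
We study the viscous gradient flow of an elastic energy on the lattice $\eps\Z^d$ that is perturbed by a random potential oscillating in the state variable. The modulus of $\Lambda$-convexity of this energy degenerates like $\eps^{-2}$. We prove that, in every dimension, the flow converges to a deterministic rate-independent system with dry friction when $\eps$ and the viscosity $\nu$ tend to zero at arbitrary relative speed. Outside an event of stretched exponentially small probability the error is $O(\eps^\alpha+\nu^\alpha)$, where $\alpha>0$ depends only on $d$. The proof is based on power-law bounds for the depinning transition of the underlying quenched Edwards--Wilkinson model. At the critical force the roughness exponent is at most $2-\alpha$. At distance $\delta$ from this force, the pinning height is at most a power of $1/\delta$ on one side, and the velocity is at least a power of $\delta$ on the other.

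\noindent
{\bf Keywords:} Stochastic homogenization, gradient system, wiggly energy, rate-independent system, depinning.
\end{abstract}

\section{Introduction}
A basic problem in evolutionary homogenization is to find the gradient system that describes a gradient flow with rapidly varying coefficients on large scales. Suppose that the energies are $\Lambda$-convex, with $\Lambda$ independent of the small scale $\eps$. Then the limit is the flow of the homogenized energy with respect to an averaged quadratic dissipation. For random coefficients this was proved by Heida, Neukamm and Varga \cite{HNV}. A uniform $\Lambda$ rules out energy landscapes with many small wells. Such \emph{wiggly} energies are the classical explanation of dry friction and hysteresis \cite{Prandtl,ACJ,Mielke}: the state is repeatedly trapped and released, and the energy lost in these jumps does not vanish with the viscosity. For a single degree of freedom this mechanism can be computed by hand. In an elastic medium the jumps combine into avalanches, and the friction threshold is the critical point of a phase transition.

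In this paper we treat such a medium. For functions $y$ on $\eps\Z^d$ that vanish outside a domain $Q$, we consider the dissipation potential and the energy
\begin{align*}
\mathcal R_{\eps,\nu}(\dot y)&=\frac\nu2\,\eps^d\sum_x r_{x/\eps}\,|\dot y(x)|^2,\\
\E_\eps(t,y)&=\eps^d\sum_x\frac12|\nabla_\eps y(x)|^2+\eps^d\sum_{x\in Q}\Big(\eps^2W_{x/\eps}\big(\eps^{-2}y(x)\big)-h(t,x)y(x)\Big).
\end{align*}
Here $\nu>0$ is the viscosity and $h$ is a loading. The coefficients $r_x$ and the forces $f_x=-W_x'$ are bounded, independent in $x\in\Z^d$, and stationary in the height variable. The energy is $\Lambda$-convex in $L^2$, in general only with $\Lambda$ of order $-\eps^{-2}$. If the potentials $W_x$ are uniformly bounded, the wiggly term disappears from the limit energy. It does not disappear from the limit evolution.

We show that there are deterministic thresholds $F_-\le F_+$ such that the solution $y_{\eps,\nu}$ of the gradient flow approaches the solution $y$ of the rate-independent system
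\begin{equation}\label{eq:intro}
\Delta y+h\in\partial\Rh(\dot y),\qquad \Rh(v)=\max\{F_+v,\,F_-v\}.
\end{equation}
More precisely, for all $\eps,\nu\in(0,1]$ we have (see Theorem \ref{thm:hom})
\[
P\Big(\sup|y_{\eps,\nu}-y|>C(\eps^\alpha+\nu^\alpha)\Big)\le C\exp(-\eps^{-\alpha}),\qquad \alpha=\alpha(d)>0 .
\]
No relation between $\eps$ and $\nu$ is imposed. The disorder need not be weak, strong, dilute, or mixing in the height variable.

In microscopic variables the flow is the lattice quenched Edwards--Wilkinson equation, and $F_\pm$ are its critical forces. The estimate above concerns this model \emph{at} its critical point, where the physics literature predicts power laws with nontrivial exponents \cite{NSTL,NF}. Our second result, Theorem \ref{thm:power}, gives one-sided power laws in every dimension. The roughness exponent at depinning is strictly smaller than its a priori bound $2$, and the exponents of the pinning height and of the velocity are finite. The proofs combine two ingredients.

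\textbf{General approach.} There is no convex cell problem to work with. We use instead the \emph{least} equilibrium with given boundary values, which is the state reached by loading from below. These states obey a comparison principle. Moreover, shifting the heights by a deterministic function $\psi$ changes the force by $\Delta\psi$ and leaves the law of the medium unchanged. This is the statistical tilt symmetry known in physics \cite{SVBO,NF}. It allows us to use a smooth function as a barrier in a small cube, unless that cube is atypical. We estimate the least equilibrium in large cubes, convert this estimate into barriers for the viscous flow, and compare the flow with the time-incremental solutions of \eqref{eq:intro}.

\textbf{Renormalization.} On each scale we keep an interval of forces. At its upper end the least equilibrium is nearly nonnegative, and at its lower end it is nearly nonpositive. We show that on a scale larger by a fixed factor, one end can be moved inwards by a fixed fraction of the length. The equation has no deterministic regularity at the small amplitudes that occur in this iteration. We therefore prove a H\"older estimate at these amplitudes from the bounds on all previous scales.

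Several ideas are borrowed. Closing a gap between two one-sided quantities is the strategy of Caffarelli and Souganidis \cite{CS} and of Armstrong and Smart \cite{AS} for fully nonlinear equations. Their equations are invariant under adding constants, whereas ours is invariant only in law. Charging a bad cube to several separated bad subcubes is the usual device of multiscale analysis, used for interfaces in \cite{BT}. The H\"older estimate follows the scheme of Avellaneda and Lin \cite{AL} and the scaling argument of Simon \cite{Simon}. Global supersolutions are built from local ones in \cite{DDS}.

\medskip
\noindent\textbf{Related results.} Limits of wiggly gradient flows with one degree of freedom are derived in \cite{ACJ,Mielke,DFM}; see \cite{Menon} for the difficulties in the vector-valued case. Mielke and Truskinovsky \cite{MT} obtain rate-independent plasticity from a one-dimensional chain of bistable viscous springs. For interfaces, periodic media are treated in \cite{DY}. In random media, pinning at small forces is proved in \cite{DDS,DJS}, and depinning and positive speed at large forces in \cite{CDL,DS}. These bounds do not reach the transition. Bodineau and Teixeira \cite{BT} ask whether the thresholds for pinning and for positive speed coincide, and give a finite-size criterion for positive speed in discrete-height models. An example in \cite{DS} shows that the thresholds can differ in correlated media. Fischer and Ingmanns \cite{FI1,FI2} prove quantitative homogenization and a criterion for ballistic motion for forced geometric flows. Under our assumptions Theorem \ref{thm:power} implies that the two thresholds agree, but its main content is the power laws, which Theorem \ref{thm:hom} requires. We know of no earlier bounds of this kind, and of no earlier convergence rate for the limit \eqref{eq:intro}, for general stationary disorder.

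\medskip
\noindent\textbf{Structure of the paper.} Section \ref{S:main} contains the setting and the two theorems. Section \ref{S:ren} develops the renormalization of least equilibria. The theorems are proved in Section \ref{S:proof}. Some standard facts are collected in Appendix \ref{S:app}.

\begin{notation}
On $\Z^d$ we write $\Delta w(x)=\sum_{|x'-x|=1}(w(x')-w(x))$. Its rescaled version on $\eps\Z^d$ is $\Delta_\eps$, and $\nabla_\eps$ is the forward difference quotient. For integers $\ell\ge1$ we set $B_\ell=\{x\in\Z^d:|x|_\infty<\ell\}$ and $\bar B_\ell=B_{\ell+1}$. For $D\subset\Z^d$, $\partial D$ is the set of sites outside $D$ with a neighbor in $D$. The parabolic boundary of $[0,s]\times D$ is $(\{0\}\times D)\cup([0,s]\times\partial D)$. Unless stated otherwise, constants $c,C>0$ depend only on $d$.
\end{notation}

\section{Homogenization of wiggly gradient flows}\label{S:main}
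We describe the random medium and the two gradient systems, and then state the results.

\begin{assumption}\label{ass}
There are $r_0,\Lambda_0>0$ such that, for $x\in\Z^d$, $r_x\in[r_0,1]$ and $f_x:\R\to[-1,1]$ is $\Lambda_0$-Lipschitz. Moreover:
\begin{enumerate}[label=(\roman*)]
\item (Independence). The pairs $(r_x,f_x)$, $x\in\Z^d$, are independent and identically distributed.
\item (Stationarity). For each $s\in\R$, the pairs $(r_x,f_x(\cdot+s))$ and $(r_x,f_x)$ have the same law.
\end{enumerate}
\end{assumption}
This assumption is in force throughout, and $P$ is the law of $\omega=(r_x,f_x)_{x}$ on the canonical product space. The bound $|f_x|\le1$ is a normalization. Examples are periodic forces with independent uniform phases and truncated Poisson shot noise. The constants in the theorems do not depend on $r_0$, $\Lambda_0$ or $P$.

\smallskip
\noindent\textbf{Heterogeneous system.} Let $Q\subset\R^d$ be open, bounded and convex. Let $T>0$ and let $h:[0,T]\times\bar Q\to\R$ be Lipschitz. The gradient flow of $\E_\eps$ with respect to $\mathcal R_{\eps,\nu}$ reads
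\begin{equation}\label{eq:het}
\nu\,r_{x/\eps}\,\dot y_{\eps,\nu}=\Delta_\eps y_{\eps,\nu}+f_{x/\eps}(\eps^{-2}y_{\eps,\nu})+h(t,x)\qquad\text{for }x\in Q\cap\eps\Z^d,
\end{equation}
with $y_{\eps,\nu}=0$ outside $Q$. The rescaled function $u(t,x)=\eps^{-2}y_{\eps,\nu}(\nu\eps^2t,\eps x)$ solves
\begin{equation}\label{eq:micro}
r_x\dot u=\Delta u+f_x(u)+g,
\end{equation}
where the \emph{force} $g$ is the rescaled loading.

\begin{remark}[Existence and comparison]
Equation \eqref{eq:micro} is a cooperative system of ordinary differential equations with Lipschitz right-hand side. It is uniquely solvable on finite sets, and on $\Z^d$ in $\ell^\infty$. A subsolution that lies below a supersolution on the parabolic boundary lies below it everywhere. On $\Z^d$ this follows from Gronwall's lemma, provided the positive part of the difference is bounded on bounded time intervals.
\end{remark}

\noindent\textbf{Effective system.} A function $w$ is a \emph{static supersolution} in $D\subset\Z^d$ with force $g$ if $\Delta w+f_x(w)+g\le0$ in $D$. Static subsolutions satisfy the reverse inequality. The critical forces are
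\begin{align*}
F_+&=\sup\{F\in\R:\text{a.s.\ there is a static supersolution $w\ge0$ in $\Z^d$ with force $F$}\},\\
F_-&=\inf\{F\in\R:\text{a.s.\ there is a static subsolution $w\le0$ in $\Z^d$ with force $F$}\}.
\end{align*}
The reflection $f_x\mapsto-f_x(-\,\cdot)$ preserves Assumption \ref{ass} and turns $F_\pm$ into $-F_\mp$. We will see that $-1\le F_-\le F_+\le1$. The effective system has the energy $\int_Q\frac12|\nabla y|^2-hy\,dx$ on $H^1_0(Q)$ and the dissipation potential $\int_Q\Rh(\dot y)\,dx$, with $\Rh$ as in \eqref{eq:intro}. Its linear part $\frac12(F_++F_-)\dot y$ could equally be counted as a loading. We call $y^0\in H^1_0(Q)$ \emph{stable} if $F_-\le\Delta y^0+h(0,\cdot)\le F_+$. For stable $y^0$ there is a unique $y\in W^{1,\infty}(0,T;H^1_0(Q))$ with
\begin{equation}\label{eq:hom}
\Delta y(t)+h(t)\in\partial\Rh(\dot y(t))\quad\text{a.e.},\qquad y(0)=y^0,
\end{equation}
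and $y(t)$ is Lipschitz in space; see Appendix \ref{S:app}.

\begin{theorem}[Homogenization]\label{thm:hom}
Let $y^0$ be stable, let $y$ solve \eqref{eq:hom}, and let $y_{\eps,\nu}$ solve \eqref{eq:het} with $y_{\eps,\nu}(0)=y^0$. There are $\alpha=\alpha(d)>0$ and $C=C(d,Q,T,h)$ such that for all $\eps,\nu\in(0,1]$,
\[
P\Big(\max_{[0,T]\times(Q\cap\eps\Z^d)}|y_{\eps,\nu}-y|>C(\eps^\alpha+\nu^\alpha)\Big)\le C\exp(-\eps^{-\alpha}).
\]
(The proof is given in Section \ref{S:proof}.)
\end{theorem}

For the second result, let $M_L^F$ be the least static supersolution in $B_L$ with force $F$ that vanishes outside $B_L$; see Lemma \ref{lem:basic}. Let $u^F$ solve \eqref{eq:micro} on $\Z^d$ with $g=F$ and $u^F(0)=0$.

\begin{theorem}[Power laws at depinning]\label{thm:power}
There are $\alpha>0$ and $C$, depending only on $d$, such that the following holds for all $\delta\in(0,\frac12]$.
\begin{enumerate}[label=(\roman*)]
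\item For all $L\ge1$, $\ P\big(\max|M_L^{F_+}|>CL^{2-\alpha}\big)\le C\exp(-L^\alpha)$.
\item If $F\le F_+-\delta$ and $\ell^\alpha\ge C/\delta$, then $\ P\big(\sup_{t\ge0}u^F(t,0)>C\ell^{2-\alpha}\big)\le C\exp(-\ell^\alpha)$.
\item If $F\ge F_++\delta$, then $\ \liminf_{t\to\infty}u^F(t,0)/t\ge\delta^C$ almost surely.
\end{enumerate}
The reflected statements hold at $F_-$.

\noindent(The proof is given in Section \ref{S:proof}.)
\end{theorem}

\begin{remark}[The friction is not trivial]
Suppose that $f_x$ a.s.\ takes a value $\le-a$ and a value $\ge a$ on $[-\lambda/2,\lambda/2]$. By stationarity we can choose $w(x)\in[0,\lambda]$ with $f_x(w(x))\le-a$. Then $\Delta w\le2d\lambda$, so $F_+\ge a-2d\lambda$. Likewise $F_-\le-a+2d\lambda$. Hence $F_-<0<F_+$ for a sine with random phases, amplitude $1$ and period $\lambda<1/(2d)$, although its mean force is zero.
\end{remark}

\begin{remark}[The exponent]
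An algebraic rate is the best one can have. If the $f_x$ are nondegenerate random constants, the static equation is linear, and $M^{F_+}_L(0)$ has standard deviation of order $L^{2-d/2}$ for $d\le3$. Our $\alpha$ is small, and we do not determine the critical exponents. Stability of $y^0$ excludes an initial jump, whose outcome can depend on the viscous dynamics. We do not treat the limit $\eps\to0$ at fixed $\nu$. The proof uses that the unknown is scalar and that the elastic energy is quadratic.
\end{remark}

\section{Renormalization of least equilibria}\label{S:ren}
Section \ref{S:least} introduces least equilibria and states the main estimate. Section \ref{S:steps} lists the steps of the renormalization. All proofs are in Section \ref{S:proofs}.

\subsection{Least equilibria and tilts}\label{S:least}
For $z\in\Z^d$ and $\varphi:\Z^d\to\R$, the \emph{tilt}
\[
\mathcal T_{z,\varphi}\,\omega=\big(r_{z+x},\,f_{z+x}(\cdot+\varphi(z+x))\big)_{x\in\Z^d}
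\]
preserves $P$. For a random variable $X$ we write $X[z,\varphi]=X\circ\mathcal T_{z,\varphi}$. If $X$ depends only on the sites in $B_\ell$, then $X[z,\varphi]$ depends only on the sites in $z+B_\ell$. So deterministic tilts in disjoint cubes produce independent copies of $X$.

\begin{lemma}[Basic properties]\label{lem:basic}
Let $D\subset\Z^d$ be finite and $b,g:\Z^d\to\R$. Among the static supersolutions in $D$ with force $g$ that equal $b$ outside $D$ there is a least one, $M(D,b,g)$. It is measurable in $\omega$, and:
\begin{enumerate}[label=(\roman*)]
\item It solves $\Delta M+f_x(M)+g=0$ in $D$.
\item In $D$ it lies below every static supersolution with force $g$ that is $\ge b$ on $\partial D$. In particular, it is nondecreasing in $b|_{\partial D}$ and in $g$.
\item If $w=M(D,b,g)$ and $D'\subset D$, then $w=M(D',w,g)$.
\item For every $\varphi$, $\ M(D,b,g)=\varphi+M(D,b-\varphi,g+\Delta\varphi)[0,\varphi]$.
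\end{enumerate}
\end{lemma}

Recall that $M_\ell^G=M(B_\ell,0,G)$ for $G\in\R$. Properties (ii)--(iv) give the following \emph{cube comparison}. Let $w=M_L^{G'}$ and $K=z+B_\ell\subset B_L$. Then
\begin{equation}\label{eq:cube}
\varphi\le w\text{ on }\partial K,\quad G'+\Delta\varphi\ge G\text{ in }K\qquad\Longrightarrow\qquad w\ge\varphi+M_\ell^G[z,\varphi](\cdot-z)\text{ in }K.
\end{equation}
The implication also holds with all three inequalities reversed.

\begin{definition}[Errors]
We set
\[
Z_\ell^+(G)=\ell^{-2}\max_{\Z^d}(-M_\ell^G),\qquad Z_\ell^-(G)=\ell^{-2}\max_{\Z^d}M_\ell^G,\qquad Z_\ell(G)=\max\{Z^+_\ell(G),Z^-_\ell(G)\}.
\]
For a random variable $X\ge0$ we set $\norm X=\sup_{\lambda>0}\lambda P(X\ge\lambda)^{1/q}$, where $q=2d+5$.
\end{definition}
The error $Z^+$ is nonincreasing in $G$, and $Z^-$ is nondecreasing. The estimates for $Z^+$ below use only \eqref{eq:cube}, its reverse, and independence. Reversing all signs therefore gives the same estimates for $Z^-$, and we write out one case only. Applying \eqref{eq:cube} with $L=\ell$ and $\varphi=\frac\mu2(x_1^2-\ell^2)$, $\mu\ge0$, we obtain
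\begin{equation}\label{eq:lip}
P\big(Z^\pm_\ell(G\mp\mu)\ge\lambda\big)\le P\big(Z^\pm_\ell(G)\ge\lambda-\tfrac\mu2\big),\qquad\norm{Z^\pm_\ell(G\mp\mu)}\le\max\{2\norm{Z_\ell^\pm(G)},\mu\}.
\end{equation}

\begin{proposition}[Critical flatness]\label{prop:flat}
There are $F_*\in[-1,1]$, $\alpha=\alpha(d)\in(0,1]$ and $C_*=C_*(d)$ such that for all $L\ge1$,
\[
P\big(Z_L(F_*)>C_*L^{-\alpha}\big)\le C_*\exp(-L^\alpha).
\]
\end{proposition}
We identify $F_*$ with $F_+$ in Lemma \ref{lem:pin}.

\subsection{The renormalization steps}\label{S:steps}
A large error in a cube requires either many bad subcubes or one very bad subcube.

\begin{lemma}[Bad subcubes]\label{lem:slab}
There are $c_0,C_0>0$ with the following property. Let $N=L/\ell\ge2$, let $1\le m\le N$ be an integer, and let $\lambda>0$ and $0\le\mu\le\lambda N$. Then
\[
P\big(\lambda<Z_L^\pm(G\pm\mu)\le2\lambda\big)\le(C_0N^{d+2})^m\Big(P\big(Z^\pm_\ell(G)\ge c_0(\mu+\lambda)\big)^m+P\big(Z^\pm_\ell(G)\ge c_0\lambda N/m\big)\Big).
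\]
\end{lemma}

As a consequence, one-sided bounds improve with the scale if we give up a little force.

\begin{lemma}[Self-improvement]\label{lem:self}
There is $n=n(d)\in4\mathbb N$ such that $\norm{Z_\ell^\pm(G)}\le\sigma$ implies
\[
\norm{Z^\pm_{n^j\ell}(G\pm n\sigma)}\le2^{-j}\sigma\qquad\text{for all }j\ge0 .
\]
\end{lemma}

We fix this $n$. Two-sided bounds on all smaller scales give continuity at the amplitude of the error.

\begin{lemma}[H\"older estimate]\label{lem:holder}
Let $R$ be a power of $n$ and $\delta>0$. Suppose that $\norm{Z_\rho(G)}\le\delta(R/\rho)^{1/2}$ for all powers $\rho$ of $n$ with $1\le\rho\le R$. Then, with probability at least $\frac34$,
\[
|M_R^G(x)-M_R^G(0)|\le C\delta R^2\,(|x|_\infty/R)^{1/2}\qquad\text{for all }x\in B_R .
\]
\end{lemma}

The last step closes the gap between the two one-sided bounds.

\begin{lemma}[Contraction]\label{lem:gap}
There are $\gamma\in(0,\frac14]$ and a power $\Theta\ge4$ of $n$, depending only on $d$, and nested intervals $I_k=[G_k^-,G_k^+]\subset[-1,1]$ of length $\delta_k=2(1-\frac\gamma2)^k$, such that
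\begin{equation}\label{eq:state}
\norm{Z^\pm_{n^j\Theta^k}(G_k^\pm)}\le2^{-j}\delta_k\qquad\text{for all }j,k\ge0.
\end{equation}
\end{lemma}

\subsection{Proofs of the statements in Section \ref{S:ren}}\label{S:proofs}
\begin{proof}[Proof of Lemma \ref{lem:basic}]
The set of supersolutions in question contains the solution of $\Delta w=-1-g$, and it is bounded below by the solution of $\Delta w=1-g$. It is closed, and the minimum of two of its elements belongs to it. So it has a least element. This element is lower semicontinuous in $\omega$, because limits of supersolutions are supersolutions.

Lowering the neighbors of a site preserves the inequality at that site. If the inequality were strict at some $x$, we could therefore lower $M(x)$ slightly. This gives (i). For (ii), replace the supersolution by $b$ outside $D$. For (iii), we have $M(D',w,g)\le w$, and $M(D',w,g)$ is a supersolution in all of $D$. Finally, (iv) is the substitution $w\mapsto w-\varphi$.
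\end{proof}

We next record what \eqref{eq:cube} says at a minimum point. For $\ell\le L$ let $\mathcal P=B_L\cap\lceil\ell/(2\sqrt d)\rceil\Z^d$. Then $\#\mathcal P\le C(L/\ell)^d$, and every site of $B_L$ is within distance $\ell/2$ of $\mathcal P$. For $p\in\mathcal P$, let $z$ be the point of $[\ell-L,L-\ell]^d$ closest to $p$, and put $K_p=z+B_\ell$. Then
\[
(p+B_\ell)\cap B_L\ \subset\ K_p\ \subset\ (p+B_{2\ell})\cap B_L .
\]

\begin{lemma}\label{lem:touch}
Let $p\in\mathcal P$, $\mu>0$ and $H\ge\mu\ell^2$. Let $\psi$ be deterministic with $G'+\Delta\psi\ge G+\mu$ in $K_p$. There is an event $\A(p,\psi,\mu)$, depending only on the sites in $K_p$, with
\[
P(\A(p,\psi,\mu))\le\frac{CH}{\mu\ell^2}\,P\Big(Z_\ell^+(G)\ge\frac\mu{4d}\Big),
\]
which occurs whenever $w=M_L^{G'}$ has the following properties: $\kappa_0=\min_{B_L}(w-\psi)$ is attained at a site $x_0$ with $|x_0-p|\le\ell/2$; $|\kappa_0|\le H$; and $w-\psi\ge\kappa_0+\mu\ell^2$ on $\partial B_L$.
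\end{lemma}
\begin{proof}
Round $\kappa_0$ down to a multiple $\kappa$ of $\mu\ell^2/(8d)$, and set $\varphi_\kappa=\psi+\kappa+\frac\mu{2d}(\ell^2-|x-p|^2)$. A site of $\partial K_p$ either lies in $\partial B_L$, or lies in $B_L$ at distance at least $\ell$ from $p$. In both cases $\varphi_\kappa\le w$ there. Also $G'+\Delta\varphi_\kappa\ge G$ in $K_p$, and $\varphi_\kappa(x_0)\ge w(x_0)+\mu\ell^2/(4d)$. By \eqref{eq:cube}, $Z_\ell^+(G)[z,\varphi_\kappa]\ge\mu/(4d)$. Let $\A$ be the union of these events over the at most $CH/(\mu\ell^2)$ possible values of $\kappa$.
\end{proof}

To move a minimum point out of a slab we use the convex function
\begin{equation}\label{eq:eta}
\eta(s)=\frac{s^2}{14\ell}\quad\text{for }|s|\le7\ell,\qquad\eta(s)=|s|-\frac{7\ell}2\quad\text{for }|s|\ge7\ell .
\end{equation}
It satisfies $0\le\eta(s)\le|s|$, and its second difference equals $1/(7\ell)$ for $|s|\le6\ell$.

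\begin{proof}[Proof of Lemma \ref{lem:slab}]
Let $w=M_L^{G+\mu}$ and suppose that $\lambda<Z^+_L(G+\mu)\le2\lambda$. For $S\subset\mathcal P$ with $\#S\le m$ define
\[
\psi_S(x)=\frac\lambda{8d}|x|^2+\frac{\lambda L}{16m}\sum_{p\in S}\eta(x_1-p_1).
\]
Then $0\le\psi_S\le\lambda L^2/4$ on $\bar B_L$. We have $\Delta\psi_S\ge\lambda/4$ everywhere, and $\Delta\psi_S\ge\lambda N/(112m)$ on the slabs $|x_1-p_1|\le6\ell$, $p\in S$. The minimum $\kappa_0$ of $w-\psi_S$ lies in $[-3\lambda L^2,-\lambda L^2]$, and $w-\psi_S\ge\kappa_0+\frac34\lambda L^2$ on $\partial B_L$. The two numbers
\[
\mu_1=\mu+\lambda/4,\qquad\mu_2=\lambda N/(112m)
\]
lie in $[\lambda/112,\frac34\lambda N^2]$. So Lemma \ref{lem:touch} applies with $H=3\lambda L^2$, with $\mu_1$ in every cube and with $\mu_2$ in the cubes contained in the slabs. In both cases its prefactor is at most $CN^2$.

We choose points $p^1,p^2,\dots\in\mathcal P$ successively. Given $S_i=\{p^1,\dots,p^{i-1}\}$, let $p^i$ be within distance $\ell/2$ of a minimum point of $w-\psi_{S_i}$. If $|p^i_1-p^j_1|\le4\ell$ for some $j<i$, then $K_{p^i}$ lies in a slab, the event $\A(p^i,\psi_{S_i},\mu_2)$ occurs, and we stop. Otherwise $K_{p^i}$ is disjoint from the earlier cubes, and $\A(p^i,\psi_{S_i},\mu_1)$ occurs. We continue at most until $i=m$.

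For a \emph{fixed} sequence $p^1,\dots,p^m$ with disjoint cubes, the functions $\psi_{S_i}$ are deterministic. The $m$ events with parameter $\mu_1$ are therefore independent. A union bound over the at most $(CN^d)^m$ sequences of length $\le m$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:self}]
Apply Lemma \ref{lem:slab} with $N=n$, $m=2$, $\mu=n\sigma/2$ and $\lambda\ge\sigma/2$. Since $(\mu+\lambda)^2\ge n\sigma\lambda/2$, we get
\[
P\big(\lambda<Z^+_{n\ell}(G+\mu)\le2\lambda\big)\le Cn^{2d+4}\Big(\frac\sigma{n\lambda}\Big)^q=\frac Cn\Big(\frac\sigma\lambda\Big)^q .
\]
We sum this over $\lambda,2\lambda,4\lambda,\dots$ and choose $n$ large. This gives $\norm{Z^+_{n\ell}(G+n\sigma/2)}\le\sigma/2$. The claim follows by iteration and by monotonicity in the force.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:holder}]
Let $w=M_R^G$ and $\mathrm d(x)=R-|x|_\infty$. Define
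\[
\mathcal H=\max\Big\{\Big(\frac{\mathrm d(x)}{|x-x'|_\infty}\Big)^{1/2}|w(x)-w(x')|\ :\ x\in B_R,\ 0<|x-x'|_\infty\le\mathrm d(x)\Big\}.
\]
It suffices to show that $P(\mathcal H>\lambda\delta R^2)\le\frac14$ for some $\lambda=\lambda(d)$. We have $\max|w|\le\sqrt\lambda\,\delta R^2$ outside an event of probability $\lambda^{-q/2}$. Suppose that this bound holds and that $\mathcal H>\lambda\delta R^2$.

\textit{Step 1. The worst scale.} Let $x,x'$ attain the maximum. Put $s=|x-x'|_\infty$ and $a_0=|w(x)-w(x')|$, so that $s/\mathrm d(x)=(a_0/\mathcal H)^2\le4/\lambda$. Let $J=J(d)\ge4$ be a constant fixed in Step 2, and assume $\lambda\ge32nJ$. Choose a power $\rho$ of $n$ with $Js\le\rho<nJs$. Then $\rho\le\mathrm d(x)/8$. Choose $z\in\lceil\rho/(nJ)\rceil\Z^d$ with $|z-x|_\infty\le s$, and $a\in2^\Z$ with $a_0\le a<2a_0$.

On $z+\bar B_\rho$ we have $\mathrm d\ge\frac34\mathrm d(x)\ge2\rho$. By the definition of $\mathcal H$, any two sites $p,p'$ of this cube satisfy
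\begin{equation}\label{eq:class}
|w(p)-w(p')|\le2a_0\Big(\frac{|p-p'|_\infty}s\Big)^{1/2}\le2a\Big(\frac{nJ|p-p'|_\infty}\rho\Big)^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:range}
\max|w|\le\mathcal H\le a\,(nJR/\rho)^{1/2},\qquad\text{and hence}\qquad a\ge\lambda\delta R^2\big(\rho/(nJR)\big)^{1/2}.
\end{equation}
Consider all functions on $z+\bar B_\rho$ whose increments are bounded by the right-hand side of \eqref{eq:class} and whose modulus is at most $a(nJR/\rho)^{1/2}$. In the maximum norm, this class has a deterministic $\frac a{16}$-net with at most $C(R/\rho)^{1/2}$ elements. Indeed, it suffices to round the values at a bounded number of sites, and one value fixes the others up to $Ca$.

\textit{Step 2. Harmonic approximation.} Take an element of the net within $a/16$ of $w$. Let $\varphi$ be harmonic in $z+B_\rho$ with the boundary values of this element. By \eqref{eq:cube} and its reverse,
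\[
|w-\varphi|\le\frac a{16}+\rho^2X\quad\text{in }z+B_\rho,\qquad X=\max_\pm Z_\rho(G)\big[z,\varphi\pm\tfrac a{16}\big].
\]
By \eqref{eq:class} and the maximum principle, $\osc\varphi\le4a_0(\rho/s)^{1/2}$. The gradient estimate (P1) of Appendix \ref{S:app} gives $|\varphi(x)-\varphi(x')|\le CJ^{-1/2}a_0$, and we fix $J$ so that this is at most $a/4$. Then $\frac a2\le a_0\le\frac a4+\frac a8+2\rho^2X$, that is, $\rho^2X\ge a/16$.

\textit{Step 3. Union bound.} For given $\rho$ and $a$ there are at most $C(R/\rho)^{d+1/2}$ choices of $z$ and of the net element. For each choice, the event $\rho^2X\ge a/16$ has probability at most $2(16\delta(R/\rho)^{1/2}\rho^2/a)^q$. Summing over the $a\in2^\Z$ allowed by \eqref{eq:range} gives $C\lambda^{-q}(\rho/R)^{q-d-1/2}$. Summing over $\rho$, we arrive at $P(\mathcal H>\lambda\delta R^2)\le\lambda^{-q/2}+C\lambda^{-q}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
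For $I_0=[-1,1]$ both errors in \eqref{eq:state} vanish by the maximum principle. Suppose that $I_0,\dots,I_k$ have been constructed. Write $\delta=\delta_k$ and $G^\pm=G_k^\pm$, and let $G$ be the midpoint of $I_k$. We work with three scales
\[
\ell=n^j\Theta^k,\qquad R=n^i\ell,\qquad L=JR .
\]
Here $J\ge n$ is a power of $n$ with $(3/4)^{J/2}\le\frac12(2n)^{-q}$. The numbers $i$, $\gamma$ and finally $j$ are chosen below, depending only on $d$. We then set $\Theta=Jn^{i+j}$, so that $L=\Theta^{k+1}$.

\textit{Step 1. A dichotomy.} By \eqref{eq:lip} and \eqref{eq:state}, for all $l\le k$ and all powers $\rho\ge\Theta^l$ of $n$,
\begin{equation}\label{eq:two}
\norm{Z_\rho(F)}\le4\delta_l\qquad\text{for every }F\in I_l .
\end{equation}
Since $\delta_l\le2^{k-l}\delta$ and $\Theta\ge4$, it follows that $\norm{Z_\rho(G)}\le8\delta(R/\rho)^{1/2}$ for all powers $\rho\le R$ of $n$. Put $a=\delta R^2/(32d)$. By Lemma \ref{lem:holder} there is $\theta=\theta(d)\le1/(2\sqrt d)$ such that, with probability at least $\frac34$, $|M_R^G(x)-M_R^G(0)|\le a$ for $|x|_\infty\le\theta R$. One of the events $M_R^G(0)\ge0$ and $M_R^G(0)\le0$ has probability at least $\frac12$. We assume that the first one does, and we will lower $G^+$. In the other case the same argument with reversed signs raises $G^-$. Thus
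\begin{equation}\label{eq:source}
P\big(M_R^G(x)\ge-a\text{ for all }|x|_\infty\le\theta R\big)\ge\tfrac14 .
\end{equation}

We fix $i\ge1$ with $\ell\le\theta R/8$. For $|z|_\infty\le L/2$, let $\Gamma_z$ equal $1$ on $E_z=\{|x-z|_\infty\le\theta R/2\}$, vanish outside $B_L$, and be harmonic elsewhere. By (P2) of Appendix \ref{S:app} there is $c_1=c_1(d)\in(0,1]$ with $\Gamma_z(x)\ge c_1$ for $|x|_\infty\le(1-\frac1{6n})L$. We set
\[
\gamma=\frac{c_1}{32dJ^2},\qquad G'=G^+-\gamma\delta,\qquad w=M_L^{G'} .
\]
Note that $\gamma\delta L^2=c_1a\le a$. By \eqref{eq:lip} and \eqref{eq:state},
\begin{equation}\label{eq:tail}
P\big(Z_L^+(G')\ge\lambda\big)\le(2^{1-j}\delta/\lambda)^q\qquad\text{for }\lambda\ge\gamma\delta .
\end{equation}
In particular, $w\ge-a$ outside an event of probability $o(1)$. Here and below, $o(1)$ is a quantity depending only on $d$ and $j$ that vanishes as $j\to\infty$.

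\textit{Step 2. One subcube lifts $w$.} Consider the disjoint cubes $z+B_R$ with $z\in2R\Z e_1$ and $|z|\le L/2$. There are at least $J/2$ of them. Let $\varphi_z=-a+\frac\delta{8d}(R^2-|x-z|^2)$. Then $G'+\Delta\varphi_z\ge G$. Also $\varphi_z\le-a$ on $\partial(z+B_R)$, and $\varphi_z\ge2a$ for $|x-z|_\infty\le\theta R$. The events in \eqref{eq:source}, tilted by $[z,\varphi_z]$, are independent. So by \eqref{eq:cube}, outside an event of probability $(3/4)^{J/2}+o(1)$, we have $w\ge-a$ and there is a $z$ with
\begin{equation}\label{eq:lift}
w(x)\ge a\qquad\text{for }|x-z|_\infty\le\theta R .
\end{equation}

\textit{Step 3. The lift spreads.} Let $\chi$ solve $\Delta\chi=-1$ in $B_L$ and vanish outside. Then $0\le\chi\le\frac12(L^2-|x|_\infty^2)$ in $B_L$. Define $\psi_z=a\Gamma_z-2\gamma\delta\chi$. This function is nonnegative where $\Gamma_z\ge c_1$. In the remaining boundary layer $\chi\le L^2/(6n)$. Hence
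\[
-\frac{\gamma\delta L^2}{3n}\le\psi_z\le a,\qquad\text{and}\qquad G'+\Delta\psi_z=G^++\gamma\delta\quad\text{in }B_L\setminus E_z .
\]
Suppose that $w\ge-a$, that \eqref{eq:lift} holds, and that $\min(w-\psi_z)\le-\gamma\delta\ell^2$. Then a minimum point $x_0$ satisfies $|x_0-z|_\infty>\theta R$, so the cube $K_p$ with $|p-x_0|\le\ell/2$ does not meet $E_z$. We apply Lemma \ref{lem:touch} with $G^+$ in place of $G$, $\mu=\gamma\delta$ and $H=\delta L^2$, and find that $\A(p,\psi_z,\gamma\delta)$ occurs. The number of pairs $(z,p)$ and the prefactor in that lemma are bounded in terms of $d$, independently of $j$. Since $\norm{Z_\ell^+(G^+)}\le2^{-j}\delta$, the union of these events has probability $o(1)$.

If $\min(w-\psi_z)>-\gamma\delta\ell^2$, then $w\ge-\gamma\delta L^2/(2n)$, because $(\ell/L)^2\le1/(6n)$. Altogether,
\[
P\Big(Z_L^+(G')>\frac{\gamma\delta}{2n}\Big)\le\frac12(2n)^{-q}+o(1).
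\]

\textit{Step 4. Conclusion.} Fix $j\ge1$ so large that the last probability is at most $(2n)^{-q}$ and that $2^{1-j}\le\gamma/(2n)$. Using this bound for $\lambda\le\gamma\delta$ and \eqref{eq:tail} for $\lambda\ge\gamma\delta$, we obtain $\norm{Z_L^+(G')}\le\gamma\delta/(2n)$. Lemma \ref{lem:self} now gives \eqref{eq:state} for $G^+_{k+1}=G'+\gamma\delta/2=G^+-\gamma\delta/2$. We keep $G^-_{k+1}=G^-$. For this endpoint \eqref{eq:state} is inherited, since $\Theta\ge n$ and $\delta_{k+1}\ge\delta_k/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let $F_*$ be the common point of the intervals $I_k$. By \eqref{eq:two} there is $\alpha_0=\alpha_0(d)>0$ with $\norm{Z_\ell(F_*)}\le C\ell^{-\alpha_0}$ for all powers $\ell$ of $n$. Also $|\Delta M_\ell^{F_*}|\le2$, so $Z_\ell(F_*)\le1$ for every $\ell$.

Let $\vartheta\in(0,\frac12)$ and let $L$ be large. Choose a power $\ell$ of $n$ such that $N=L/\ell\in[L^\vartheta,nL^\vartheta)$. Apply Lemma \ref{lem:slab} with $\mu=0$, $m=\lfloor\sqrt N\rfloor$ and $\lambda\ge\lambda_0=2/(c_0\sqrt N)$. The second term there vanishes, because $c_0\lambda N/m\ge2$. The first term is at most
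\[
\big(CN^{d+2+q/2}\ell^{-q\alpha_0}\big)^m\le e^{-m},
\]
provided $\vartheta=\vartheta(d)$ is small and $L\ge C$. Summing over the $O(\log L)$ values $\lambda=2^l\lambda_0\le1$ and over both signs proves the claim with $\alpha=\vartheta/3$.
\end{proof}

\section{Proof of Theorems \ref{thm:hom} and \ref{thm:power}}\label{S:proof}
We first turn Proposition \ref{prop:flat} into barriers for the viscous flow. Lemma \ref{lem:pin} provides static barriers below the critical force. Lemmas \ref{lem:dtouch}--\ref{lem:depin} provide moving barriers above it. Until the proofs of the theorems, $\alpha$ is the exponent of Proposition \ref{prop:flat}, and $\beta=\min\{\alpha/2,1/8\}$.

\begin{lemma}[Pinning]\label{lem:pin}
We have $F_*=F_+$ and $F_-\le F_+$. Let $\psi:\Z^d\to\R$ be deterministic, $\delta>0$, and $\ell^\alpha\ge16dC_*/\delta$. With probability at least $1-C\exp(-\ell^\alpha/2)$ there is a static supersolution $\bar w$ in $\Z^d$ with force $F_+-\delta-\Delta\psi$ such that
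\[
\psi(x)\le\bar w(x)\le\psi(x)+C(\ell+|x|)^{2-\alpha}\qquad\text{for all }x .
\]
\end{lemma}
\begin{proof}
We first construct $\bar w$ with $F_*$ in place of $F_+$. For $z\in\Z^d$ let $\ell_z=\ell+\lfloor|z|_\infty/2\rfloor$, $a_z=C_*\ell_z^{2-\alpha}$, and
\[
\varphi_z=\psi+a_z+\frac\delta{2d}|x-z|^2,\qquad w_z=\varphi_z+M^{F_*}_{\ell_z}[z,\varphi_z](\cdot-z).
\]
Then $w_z$ is a static solution in $z+B_{\ell_z}$ with force $F_*-\delta-\Delta\psi$. By Proposition \ref{prop:flat} and a union bound, with the stated probability we have $|w_z-\varphi_z|\le a_z$ for all $z$. Each $x$ lies in finitely many of the cubes $z+B_{\ell_z}$. Let $\bar w(x)$ be the minimum of the corresponding values $w_z(x)$. Then $\psi\le\bar w$, and $\bar w(x)\le w_x(x)\le\psi(x)+2a_x$.

If $x\in\partial(z+B_{\ell_z})$, then $\ell_x\le2\ell_z$, and therefore
\[
w_z(x)\ge\psi(x)+\frac\delta{2d}\ell_z^2\ge\psi(x)+8a_z\ge\psi(x)+2a_x\ge\bar w(x).
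\]
So if $\bar w(x)=w_z(x)$ at a site $x$ of the cube around $z$, then $\bar w\le w_z$ at all neighbors of $x$. Hence $\bar w$ is a supersolution.

Taking $\psi=0$ and letting $\ell\to\infty$ shows that $F_+\ge F_*$. For $F>F_*$, apply \eqref{eq:cube} with $\varphi=\frac{F-F_*}{2d}(L^2-|x|^2)$. This gives
\begin{equation}\label{eq:above}
M_L^F(0)\ge\frac{F-F_*}{4d}L^2\qquad\text{with probability tending to one}.
\end{equation}
A nonnegative supersolution in $\Z^d$ would dominate every $M_L^F$. Thus $F_+=F_*$. By reflection, the greatest static subsolution in $B_L$ with force $F_-$ and zero boundary values is $o(L^2)$ in probability. It dominates the solution $M_L^{F_-}$, so \eqref{eq:above} forces $F_-\le F_+$.
\end{proof}

For $|G|\le2$ and $0<v\le1$, let $U=U_\ell^{G,v}$ solve \eqref{eq:micro} in $B_\ell$ with force $G$, with $U(0)=0$ and $U=vt$ outside $B_\ell$. Comparison with $vt\pm2(\ell^2-x_1^2)$ gives
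\begin{equation}\label{eq:triv}
|U-vt|\le2(\ell^2-x_1^2)\qquad\text{in }B_\ell .
\end{equation}
We measure how far $U$ lags behind its boundary values by
\[
Y_\ell(G,v)=\ell^{-2}\max\big\{vt-U(t,x):0\le t\le\ell^2/v,\ x\in B_\ell\big\}.
\]
We call $(\ell,G,v)$ \emph{good} if $P(Y_\ell(G,v)>\ell^{-\beta})\le\exp(-\ell^\beta)$. Increasing $G$ within $[-2,2]$ preserves this property. The following lemma is the dynamic version of Lemma \ref{lem:touch}.

\begin{lemma}\label{lem:dtouch}
Let $(\ell,G,v)$ be good, $4\ell^{-\beta}\le\mu\le1$, $0\le v'\le(1-\mu)v$, $s>0$ and $H\ge1$. Let $D$ be finite, $z\in D$, and let $\psi$ be deterministic. There is an event of probability at most $CH(1+sv)\exp(-\ell^\beta)$, depending only on the sites in $z+B_\ell$, which occurs whenever some function $u$ has the following properties:
\begin{enumerate}[label=(\alph*)]
\item $u$ is a supersolution of \eqref{eq:micro} in $[0,s]\times D$ with force $G+2d\mu-\Delta\psi$;
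\item the minimum $\kappa_0$ of $u-\psi-v't$ over $[0,s]\times D$ is attained at a point $(t_0,z)$, and $|\kappa_0|\le H$;
\item $u-\psi-v't\ge\kappa_0+3\ell^2$ on the parabolic boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau=\mu\ell^2/(v-v')$, so that $4/v\le\tau\le\ell^2/v$. Choose $t_1\in\frac\tau2\Z$ with $\frac\tau2\le t_0-t_1\le\tau$, and let $t_2=\max\{t_1,0\}$. Define
\[
\Phi(t,x)=\psi(x)+\lfloor\kappa_0\rfloor+v't+(v-v')(t-t_1)-\mu|x-z|^2,\qquad\varphi=\Phi(t_2,\cdot).
\]
Then $\Phi=\varphi+v(t-t_2)$. The function $V=\varphi+U_\ell^{G,v}[z,\varphi](t-t_2,x-z)$ solves \eqref{eq:micro} in $z+B_\ell$ with the force in (a). It equals $\Phi$ at time $t_2$ and outside $z+B_\ell$, and $V\le\Phi+2\ell^2$ by \eqref{eq:triv}.

We compare $V$ and $u$ on $[t_2,t_0]\times(D\cap(z+B_\ell))$. In this time interval,
\[
\Phi\le\psi+v't+\kappa_0+\mu(\ell^2-|x-z|^2).
\]
So $V\le u$ on $\partial D$ by (c), and on $D\setminus(z+B_\ell)$ by (b). At time $t_2$ we have $V\le u$ by (b) if $t_1\ge0$, and by (c) if $t_1<0$. The comparison principle gives
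\[
u(t_0,z)\ge\Phi(t_0,z)-\ell^2Y_\ell(G,v)[z,\varphi]\ge u(t_0,z)-1+\tfrac12\mu\ell^2-\ell^2Y_\ell(G,v)[z,\varphi].
\]
Hence $Y_\ell(G,v)[z,\varphi]>\ell^{-\beta}$. The function $\varphi$ is determined by $\lfloor\kappa_0\rfloor$ and $t_1$, and this pair takes at most $CH(1+sv)$ values.
\end{proof}

\begin{lemma}[Speed in large cubes]\label{lem:speed}
For $\delta\in(0,\frac12]$ and $L\ge\delta^{-C}$ there is $v\in[\delta^C,1]$ such that $(L,F_++\delta,v)$ is good.
\end{lemma}
\begin{proof}
\textit{Step 1. For $\ell\ge C$, the triple $(\ell,F_++\ell^{-\beta},\ell^{-d-1})$ is good.} Write $G=F_++\ell^{-\beta}$, $v=\ell^{-d-1}$, $U=U_\ell^{G,v}$ and $b=\ell^{2-\beta}/4$. For integers $-1\le i\le4\ell^\beta$ let $w_i=M(B_\ell,ib,F_+)$ and $t_i=ib/v$. By Lemma \ref{lem:basic}(iv) and Proposition \ref{prop:flat}, with probability at least $1-\exp(-\ell^\beta)$ we have $|w_i-ib|\le b$ for all these $i$. We work on this event. Then $w_{-1}\le0$ is a static subsolution with force $G$, so $U\ge-2b$ at all times. Thus $vt-U\le3b$ for $t\le t_1$.

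For $i\ge0$, let $V$ solve \eqref{eq:micro} in $B_\ell$ with force $G$ for $t\ge t_i$, with boundary value $ib$ and $V(t_i)=ib-2(\ell^2-x_1^2)$. By \eqref{eq:triv}, $V\le U$. The initial state is a static subsolution, so $V$ is nondecreasing in time. Also $|V-ib|\le2\ell^2$. Whenever $V(t)$ is not a static supersolution with force $F_+$, some site moves with speed at least $\ell^{-\beta}$. Since the total displacement is at most $C\ell^{d+2}$, this cannot last longer than $C\ell^{d+2+\beta}<b/v$. By Lemma \ref{lem:basic}(ii) and monotonicity, $V(t)\ge w_i\ge(i-1)b$ for $t\ge t_{i+1}$. So $vt-U\le3b$ on $[t_{i+1},t_{i+2}]$. Altogether $Y_\ell(G,v)\le\frac34\ell^{-\beta}$.

\textit{Step 2. Passing to a larger scale.} Let $(\ell,G,v)$ be good, with $\ell\ge C$ and $|G|\le\frac32$. Put $\mu=4\ell^{-\beta}$, $G'=G+2d\mu$ and $v'=(1-\mu)v$. We claim that $(L,G',v')$ is good for $\ell^2\le L\le\ell^4$.

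Let $U=U_L^{G',v'}$ and $m=\lceil L^\beta\rceil$. For $S\subset B_L$ with $\#S\le m$ set $\psi_S=35\ell\sum_{z\in S}\eta(x_1-z_1)$, with $\eta$ from \eqref{eq:eta}. Then $0\le\psi_S\le70m\ell L\le\frac12L^{2-\beta}$ on $\bar B_L$. We have $\Delta\psi_S\ge0$ everywhere, and $\Delta\psi_S\ge5$ on the slabs $|x_1-z_1|\le6\ell$, $z\in S$.

Suppose that $Y_L(G',v')>L^{-\beta}$. Then the minimum of $U-\psi_S-v't$ over $[0,L^2/v']\times B_L$ lies in $[-3L^2,-L^{2-\beta}]$. So (a)--(c) of Lemma \ref{lem:dtouch} hold with $D=B_L$, $H=3L^2$ and $s=L^2/v'$. At a minimum point we have $\dot U\le v'$ and $\Delta U\ge\Delta\psi_S$. The equation then gives $\Delta\psi_S\le4$, so this point lies outside the slabs.

As in the proof of Lemma \ref{lem:slab}, we start from $S=\emptyset$ and add the site of a minimum point to $S$, $m$ times. The resulting cubes $z+B_\ell$ are disjoint, and in each of them the event of Lemma \ref{lem:dtouch} occurs. For a fixed sequence of sites these events are independent. Therefore
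\[
P\big(Y_L(G',v')>L^{-\beta}\big)\le\big(CL^{d+4}\exp(-\ell^\beta)\big)^m\le\exp(-L^\beta).
\]

\textit{Step 3. Iteration.} Let $\ell_i=\ell_0^{2^i}$, where $\ell_0=\lceil\delta^{-C}\rceil$ is so large that Steps 1 and 2 apply and $9d\sum_i\ell_i^{-\beta}\le\delta$. Every $L\ge\ell_0^2$ lies in some interval $[\ell_j^2,\ell_j^4]$. We apply Step 1 at scale $\ell_0$, and then Step 2 along $\ell_0,\ell_1,\dots,\ell_j,L$. The final force is at most $F_++\delta$, and the final speed is at least $\frac12\ell_0^{-d-1}$.
\end{proof}

\begin{lemma}[Depinning]\label{lem:depin}
There is $C_1=C_1(d)\ge1$ with the following property. Let $\delta\in(0,\frac12]$, $\ell\ge\delta^{-C_1}$, $0<s\le\ell^6$ and $D\subset B_{\ell^6}$, and let $\psi$ be deterministic. With probability at least $1-C\exp(-\ell^\beta/2)$, every supersolution $u$ of \eqref{eq:micro} in $[0,s]\times D$ with force $F_++\delta-\Delta\psi$ satisfies
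\[
u\ge\psi+\delta^{C_1}t\ \text{ on the parabolic boundary}\quad\Longrightarrow\quad u\ge\psi+\delta^{C_1}t-3\ell^2\ \text{ in }[0,s]\times D .
\]
\end{lemma}
\begin{proof}
Let $G=F_++\delta/2$, $\mu=\delta/(4d)$ and $v'=\delta^{C_1}$. If $C_1$ is large, then $\mu\ge4\ell^{-\beta}$, and Lemma \ref{lem:speed} gives $v\ge2v'$ such that $(\ell,G,v)$ is good. The function $\tilde u=u-\psi-v't$ satisfies $r_x\partial_t\tilde u\ge\Delta\tilde u-3$, so $\tilde u\ge-2\ell^{12}$ by the maximum principle. If $\min\tilde u<-3\ell^2$, then (a)--(c) of Lemma \ref{lem:dtouch} hold for some $z\in D$, with $H=2\ell^{12}$. The union of the corresponding events has probability at most $C\ell^{6d+18}\exp(-\ell^\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Part (i) is Proposition \ref{prop:flat}, since $F_*=F_+$. For (ii), apply Lemma \ref{lem:pin} with $\psi=0$. The comparison principle gives $u^F(t,0)\le\bar w(0)\le C\ell^{2-\alpha}$ for all $t$. This yields (ii) after decreasing $\alpha$.

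For (iii), let $s=2^k$, $\ell=\lceil s^{1/4}\rceil$, $D=B_s$ and $\psi=-\frac\delta{4d}|x|^2$. Then $F\ge F_++\frac\delta2-\Delta\psi$. Since $u^F\ge-2t/r_0$, for large $k$ we have $u^F\ge\psi+t$ on $[0,s]\times\partial D$. Also $u^F(0)\ge\psi$. By Lemma \ref{lem:depin} and the Borel--Cantelli lemma, almost surely and for all large $k$,
\[
u^F(t,0)\ge(\delta/2)^{C_1}t-3\ell^2\qquad\text{for }0\le t\le2^k .
\]
Taking $t\in[2^{k-1},2^k]$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
In this proof constants may also depend on $Q$, $T$ and $h$. We write $y_\eps=y_{\eps,\nu}$ and extend $h$ constantly beyond time $T$. By reflection it suffices to bound $y_\eps-y$ from above.

By \eqref{eq:lipspace}, $|y^0|\le C\dist(\cdot,\partial Q)$. Let $s(x)$ be $\eps$ plus the signed distance to a supporting hyperplane of $Q$, counted positive towards $Q$. Comparison with the barriers $\pm Cs(\operatorname{diam}Q+3-s)$ gives
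\begin{equation}\label{eq:bdry}
|y_\eps(t,x)|\le C\big(\dist(x,\partial Q)+\eps\big).
\end{equation}
In particular, $y_\eps-y$ is bounded. Define
\[
\delta=\max\{\eps,\nu\}^{\alpha/(2C_1+2)},\qquad\tau=\sqrt\delta,\qquad t_k=k\tau .
\]
We may assume that $\delta$ is small. Note that $\eps,\nu\le\delta^{2C_1+2}$ and $\eps^\alpha\le\delta^2$.

\textit{Step 1. Monotone load steps.} Let $A$ be the Lipschitz constant of $h$. Set $h_{-1}=h(0)$. For $k\ge0$ set $h_k=h(t_k)+A\tau$ if $k$ is even, and $h_k=h(t_k)+3A\tau$ if $k$ is odd. Then $h\le h_k\le h+4A\tau$ on $[t_k,t_{k+1}]$. For each $k$, either $h_k\ge h_{k-1}$ everywhere or $h_k\le h_{k-1}$ everywhere. Let $\zeta_{-1}=y^0$, and let $\zeta_k\in H^1_0(Q)$ solve
\[
\Delta\zeta_k+h_k\in\partial\Rh(\zeta_k-\zeta_{k-1}).
\]
Then $F_-\le\Delta\zeta_k+h_k\le F_+$. By \eqref{eq:lipspace} the $\zeta_k$, extended by zero, are uniformly Lipschitz. By Lemma \ref{lem:incr}, $\zeta_k\ge\zeta_{k-1}$ in a step with increasing load, and $\zeta_k\le\zeta_{k-1}$ in a step with decreasing load.

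Now subdivide the time steps. On the fine grid we compare the incremental solutions for the loads $h$ with those for the repeated loads $h_k$, using Lemma \ref{lem:incr}. Letting the mesh tend to zero, we obtain $|\zeta_k-y(t)|\le C\tau$ for $t\in[t_k,t_{k+1}]$. Consequently
\begin{equation}\label{eq:close}
\zeta_k^*:=\max\{\zeta_k,\zeta_{k-1}\}\le y(t)+C\tau\qquad\text{for }t\in[t_k,t_{k+1}].
\end{equation}
We will prove the following, with $e_k=C_2k\delta$ and a suitable constant $C_2$. If $y_\eps(t_k)\le\zeta_{k-1}+e_k$, then, outside an event of small probability,
\begin{equation}\label{eq:ind}
y_\eps\le\zeta_k^*+e_{k+1}\ \text{ on }[t_k,t_{k+1}],\qquad y_\eps(t_{k+1})\le\zeta_k+e_{k+1}.
\end{equation}

\textit{Step 2. Lattice barriers.} Let $\zeta$ be $\zeta_k$ or $\zeta_{k-1}$. Suppose that $\Delta\zeta+h_k\le F$ in an open set $O\subset Q$, for some constant $F$. Let $O_\delta=\{x\in\eps\Z^d:\dist(x,\R^d\setminus O)>\delta\}$. The mollification $\zeta^\delta$ of $\zeta$ at scale $\delta$ satisfies $|\zeta^\delta-\zeta|\le C\delta$ and $|\Delta_\eps\zeta^\delta-\Delta\zeta^\delta|\le C\eps^2\delta^{-3}\le C\delta$. Adding a concave paraboloid of size $C\delta$, we obtain a deterministic function $\Psi$ with
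\begin{equation}\label{eq:Psi}
\zeta\le\Psi\le\zeta+C\delta\ \text{ within distance $1$ of }Q,\qquad\Delta_\eps\Psi+h_k\le F-\delta\ \text{ on }O_\delta .
\end{equation}

\textit{Step 3. The solution does not overshoot.} We have $\Delta\zeta_k^*+h_k\le F_+$ in $Q$. Indeed, $\zeta_k^*=\zeta_k$ in an increasing step, while $\zeta_k^*=\zeta_{k-1}$ and $h_k\le h_{k-1}$ in a decreasing step. Take $\Psi$ from \eqref{eq:Psi} with $\zeta=\zeta_k^*$, $O=Q$ and $F=F_+$. By \eqref{eq:bdry} and the induction hypothesis, $\Psi'=\Psi+e_k+C\delta$ dominates $y_\eps$ on the parabolic boundary of $[t_k,t_{k+1}]\times Q_\delta$.

Apply Lemma \ref{lem:pin} with $\psi=\eps^{-2}\Psi'(\eps\,\cdot)$ and $\ell=\lceil1/\eps\rceil$. On $Q_\delta$ the force $h$ is at most $F_+-\delta-\Delta_\eps\Psi'$. So, outside an event of probability $C\exp(-\eps^{-\alpha}/2)$, equation \eqref{eq:het} has a time-independent supersolution in $Q_\delta$ that lies between $\Psi'$ and $\Psi'+C\eps^\alpha$. By comparison, and by \eqref{eq:bdry} outside $Q_\delta$,
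\begin{equation}\label{eq:over}
y_\eps\le\zeta_k^*+e_k+C\delta\qquad\text{on }[t_k,t_{k+1}].
\end{equation}
In an increasing step this proves \eqref{eq:ind}.

\textit{Step 4. The solution does not lag.} Consider a decreasing step and let $O=\{\zeta_k<\zeta_{k-1}\}$. Then $\Delta\zeta_k+h_k=F_-$ in $O$. Outside $O_\delta$ we have $\zeta_{k-1}\le\zeta_k+C\delta$ by Lipschitz continuity. Hence, by \eqref{eq:over}, $y_\eps\le\zeta_k+e_k+C\delta$ outside $O_\delta$ during the whole step. Take $\Psi$ from \eqref{eq:Psi} with $\zeta=\zeta_k$ and $F=F_-$, and let $\Psi'=\Psi+e_k+C\delta$. Then $y_\eps\le\Psi'$ on $\partial O_\delta$ during the step. By \eqref{eq:bdry} there is a constant $H_0$ with $y_\eps\le\Psi'+H_0$ on $O_\delta$ at all times.

We pass to microscopic variables and use the reflection of Lemma \ref{lem:depin}, with
\[
D=\eps^{-1}O_\delta,\qquad\psi=\eps^{-2}(\Psi'(\eps\,\cdot)+H_0),\qquad\ell=\lceil\eps^{-1/2}\rceil,\qquad s=H_0\eps^{-2}\delta^{-C_1}.
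\]
For small $\delta$ we have $\ell\ge\delta^{-C_1}$, $s\le\ell^6$, $D\subset B_{\ell^6}$ and $\nu\eps^2s\le\tau$. So the last $s$ units of microscopic time before $t_{k+1}$ lie within the step, and we count time from the beginning of this window. There $u$ is a subsolution with force $F_--\delta-\Delta\psi$, and $u\le\psi-\delta^{C_1}t$ on the parabolic boundary. Outside an event of probability $C\exp(-\eps^{-\beta/2}/2)$, we conclude that
\[
y_\eps(t_{k+1})\le\Psi'+3\eps^2\ell^2\le\zeta_k+e_k+C\delta\qquad\text{on }O_\delta .
\]
This proves \eqref{eq:ind} in a decreasing step. The constants in Steps 3 and 4 do not depend on $e_k$, so we may fix $C_2$ accordingly.

\textit{Step 5. Conclusion.} The hypothesis holds for $k=0$. There are at most $C/\tau$ steps, so $e_k\le C\delta/\tau=C\tau$. By \eqref{eq:close} and \eqref{eq:ind}, we have $y_\eps\le y+C\tau$ on $[0,T]$, outside an event of probability at most
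\[
C\tau^{-1}\big(\exp(-\eps^{-\alpha}/2)+\exp(-\eps^{-\beta/2}/2)\big).
\]
Since $\tau\ge\eps$ and $\tau=\max\{\eps,\nu\}^{\alpha/(4C_1+4)}$, the theorem follows with a smaller exponent, which still depends only on $d$.
\end{proof}

\appendix
\section{Potential theory and incremental problems}\label{S:app}
We use two standard facts about the lattice Laplacian; see \cite{LL}.
\begin{enumerate}[label=(P\arabic*)]
\item If $\varphi$ is harmonic in $B_\rho$ and $|x|_\infty,|x'|_\infty\le\rho/2$, then $|\varphi(x)-\varphi(x')|\le C\rho^{-1}|x-x'|\osc_{B_\rho\cup\partial B_\rho}\varphi$.
\item For $\theta_1,\theta_2\in(0,1)$ there is $c=c(d,\theta_1,\theta_2)>0$ with the following property, for all $L$ and all sites $z$ with $|z|_\infty\le L/2$. The simple random walk started at a site $x$ with $|x|_\infty\le(1-\theta_1)L$ hits $\{|\cdot-z|_\infty\le\theta_2L\}$ before leaving $B_L$ with probability at least $c$.
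\end{enumerate}
The second fact is a consequence of the invariance principle. The hitting probability is the harmonic function $\Gamma_z$ in the proof of Lemma \ref{lem:gap}.

For bounded convex $Q$, barriers at supporting hyperplanes and the interior gradient estimate give
\begin{equation}\label{eq:lipspace}
\|\nabla\zeta\|_{L^\infty(Q)}\le C(Q)\|\Delta\zeta\|_{L^\infty(Q)}\qquad\text{for }\zeta\in H^1_0(Q).
\end{equation}
Given $\zeta^0\in H^1_0(Q)$ and $g\in L^\infty(Q)$, the functional $\int_Q\frac12|\nabla\zeta|^2-g\zeta+\Rh(\zeta-\zeta^0)\,dx$ has a unique minimizer $S(\zeta^0,g)\in H^1_0(Q)$. It is characterized by $\Delta\zeta+g\in\partial\Rh(\zeta-\zeta^0)$ a.e.

\begin{proposition}[{\cite{MTh}, \cite[Chapter 3]{MR}}]
For Lipschitz $h$ and stable $y^0$, problem \eqref{eq:hom} has a unique solution $y\in W^{1,\infty}(0,T;H^1_0(Q))$. For partitions $(s_j)$ of $[0,T]$, the iterates $y_j=S(y_{j-1},h(s_j))$, $y_0=y^0$, satisfy $\max_j\|y_j-y(s_j)\|_{H^1}\to0$ as the mesh tends to zero.
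\end{proposition}

\begin{lemma}[Comparison for incremental problems]\label{lem:incr}
Let $\chi_Q\in H^1_0(Q)$ solve $-\Delta\chi_Q=1$, and let $\sigma\ge0$. If $g_1\le g_2+\sigma$ and $\zeta_1^0\le\zeta_2^0+\sigma\chi_Q$, then
\[
S(\zeta_1^0,g_1)\le S(\zeta_2^0,g_2)+\sigma\chi_Q .
\]
Moreover, $S(\zeta,g)=\zeta$ whenever $F_-\le\Delta\zeta+g\le F_+$. In particular, repeating a load does not change the state.
\end{lemma}
\begin{proof}
Let $\zeta_i=S(\zeta_i^0,g_i)$ and $\xi=\zeta_1-\zeta_2-\sigma\chi_Q$. On $\{\xi>0\}$ we have $\zeta_1-\zeta_1^0>\zeta_2-\zeta_2^0$. Monotonicity of $\partial\Rh$ gives $\Delta\zeta_1+g_1\ge\Delta\zeta_2+g_2$ there, and hence $\Delta\xi\ge0$. Testing with $\xi_+$ shows that $\xi_+=0$. The second claim holds because $\partial\Rh(0)=[F_-,F_+]$.
\end{proof}

\end{document}
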